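\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\A{\mathbb A}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\Qbar{\overline{\Q}}
\def\g{\mathfrak g}\def\q{\mathfrak q}\def\p{\mathfrak p}
\def\EE{\mathcal E}\def\cF{\mathcal F}\def\CA{\mathcal A}\def\cC{\mathcal C}
\def\<{\langle}\def\>{\rangle}
\def\half{\tfrac12}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Deligne's conjecture over CM-fields in arbitrary weight]{Period relations and Deligne's conjecture over CM-fields in arbitrary weight}
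\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deligne's conjecture, up to algebraic factors, for all critical values of tensor products of the motives that Grobner, Harris and Lin attach to conjugate self-dual cuspidal representations of $\GL(n)$ over an arbitrary CM-field. We assume no regularity condition, no non-vanishing conjecture and no conjecture on archimedean integrals. In the same generality we factor the Petersson norms of holomorphic forms on unitary groups as the Tate conjecture predicts. Irregular weights, such as constant coefficients, are reached by pairing endoscopic limits of discrete series with coherent Eisenstein classes on the unitary axis.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper concerns the critical values of Rankin--Selberg $L$-functions and the periods of the motives found in the cohomology of ball quotients. Let $F$ be a CM-field of degree $2d$, with CM type $\Sigma$. Let $\Pi$ and $\Pi'$ be cohomological conjugate self-dual cuspidal automorphic representations of $\GL_n(\A_F)$ and $\GL_{n'}(\A_F)$. We keep the standing hypothesis of Grobner, Harris and Lin \cite{GHL}:
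\begin{itemize}
\item[(D)] the representation descends to a unitary group of every signature.
\end{itemize}
It is automatic in odd rank, and in even rank it is a condition at one finite place. It is needed to define the Petersson norms $P^{(I)}(\Pi)$, $I\in\{0,\dots,n\}^\Sigma$, of the arithmetic holomorphic forms that descend $\Pi$. We write $\alpha\sim\beta$ if $\alpha\in\Qbar\cdot\beta$. As in \cite{GHL}, $p(\check\xi_\Pi,\imath)$ denotes the CM-period of the central character $\xi_\Pi$.

\begin{thm}\label{thmA}
Let $\Pi$ and $\Pi'$ satisfy {\rm(D)}. There are positive real numbers $P^{(i)}(\Pi,\imath)$, depending only on $\Pi$, with
$$P^{(I)}(\Pi)\sim\prod_{\imath\in\Sigma}P^{(I_\imath)}(\Pi,\imath),\qquad P^{(0)}(\Pi,\imath)\sim P^{(n)}(\Pi,\imath)^{-1}\sim p(\check\xi_\Pi,\bar\imath),$$
such that at every critical point $s_0$
$$L^S(s_0,\Pi\times\Pi')\sim(2\pi i)^{dnn's_0}\prod_{\imath\in\Sigma}\Big[\prod_{i=0}^nP^{(i)}(\Pi,\imath)^{sp(i,\Pi;\Pi',\imath)}\prod_{j=0}^{n'}P^{(j)}(\Pi',\imath)^{sp(j,\Pi';\Pi,\imath)}\Big].$$
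\end{thm}

Here, if $\{(z/\bar z)^a\}$ and $\{(z/\bar z)^b\}$ are the infinity types at $\imath$, the split index $sp(i,\Pi;\Pi',\imath)$ is the number of $b$ for which exactly $i$ of the sums $a+b$ are negative.

Now descend $\Pi$ to any unitary group of signature $(n-1,1)$ at $\imath$ and $(n,0)$ elsewhere. The cohomology of its Shimura variety contains a motive $M(\Pi)$ of rank $n$. Let $Q_j(\Pi,\imath)$ be the Petersson norm of an arithmetic class of this descent in coherent cohomology of degree $j-1$, normalized as in \S\ref{sect:Q}. Our main result is the following.

\begin{thm}\label{thmB}
Let $\Pi$ and $\Pi'$ satisfy {\rm(D)}.
\begin{itemize}
\item[(a)] For $1\le i\le n$ and $\imath\in\Sigma$,
$$P^{(i)}(\Pi,\imath)\sim P^{(0)}(\Pi,\imath)\,Q_1(\Pi,\imath)\cdots Q_i(\Pi,\imath).$$
\item[(b)] For every critical integer $m$, and at every embedding of the coefficient field,
$$L(m,M(\Pi)\otimes M(\Pi'))\sim(2\pi i)^{dnn'm}\,c^{\pm}\big(R_{F/\Q}(M(\Pi)\otimes M(\Pi'))\big).$$
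\end{itemize}
\end{thm}

Part (b) is Deligne's conjecture \cite{Del} up to an algebraic factor. Part (a) shows in particular that the $Q_j(\Pi,\imath)$ do not depend on the chosen descent, and that their product is a CM-period.

\subsection*{Earlier work}
These are the two main theorems of \cite{GHL}. There they are conditional on a non-vanishing conjecture for twisted central values and, for the second, on the rationality of certain archimedean integrals. They also require regular weights; for the factorization, $\Pi$ must be $(n-1)$-regular. The sequel \cite{GHL2} uses announced joint work with Raghuram to avoid the non-vanishing conjecture. It assumes $5$-regularity and a further regularity condition on the pair for the first theorem, and $(n+4)$-regularity of $\Pi$ for the second, which it obtains up to an undetermined archimedean constant. Januszewski \cite{Jan} has computed the archimedean integrals, under a gap condition on the weights. His global application keeps the non-vanishing conjecture and $(n-1)$-regularity. Over imaginary quadratic fields, Harris \cite{H07} had proved (a) up to an archimedean factor under a regularity hypothesis. For the factorization over the archimedean places see \cite{Lin,Lin2,Fac}.

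\subsection*{What is not proved}
Our relations hold modulo $\Qbar^\times$. The conditional results of \cite{GHL} are more precise: they specify a number field and are equivariant under ${\rm Aut}(\C/F^{Gal})$. We do not prove this refinement, and we do not remove (D). Like \cite{GHL}, we rely on the endoscopic classification for unitary groups \cite{Mok,KMSW,AGIKMS}.

\subsection*{About the proofs}
The strategy of combining cup products in coherent cohomology with the Ichino--Ikeda--Neal Harris (IINH) formula is that of \cite{H14,GHL}. Restriction to a smaller unitary group brings two adjacent Hodge numbers closer together. If they were already consecutive, the restricted class has singular infinitesimal character, and the method of Burger and Sarnak no longer shows that it is non-zero. This is the obstacle in irregular weight.

We construct the singular representation as an endoscopic sum $\sigma_1\boxplus\sigma_2$ of two regular ones. We can make the central values $L(\half,\Pi\times\sigma_i^\vee)$ non-zero only if the total rank of the $\sigma_i$ is too large for a cup product. We therefore enlarge $\Pi$ to $\Pi\boxplus\rho\boxplus\rho$ by an Eisenstein series on the unitary axis. The auxiliary $\rho$ counts twice in the rank but only once in the non-vanishing conditions, and so $\sigma_1$, $\rho$, $\sigma_2$ can be chosen in this order (Lem.\ \ref{zigzag}).

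For Thm.\ \ref{thmA} we fill the gaps between the weights with auxiliary cusp forms in place of the characters of \cite{GHL}. We then show that the modular symbol of two Eisenstein classes on $\GL(N)\times\GL(N-1)$ is rational after regularization by a Hecke operator. An analytic regularization of such integrals is due to Ichino and Yamana \cite{IY}. Archimedean constants are never computed. As in \cite{Lin,GL,Chen}, they are determined by examples built from Hecke characters.

\numberwithin{equation}{section}
\section{Preliminaries}

\subsection{Conventions}
Let $F^+$ be the maximal totally real subfield of $F$, and $\varepsilon_{F/F^+}$ the quadratic character. The letter $v$ denotes an archimedean place, with embedding $\imath_v\in\Sigma$. For $z\in\C^\times$ let $[z]$ be the class of $\log|z|$ in the $\Q$-vector space $\mathcal R=\R/\log|\Qbar^\times|$.

We write $X\equiv Y$ if $X-Y\in\mathcal R$ depends only on $F$ and on the archimedean components of the representations in question. Hermitian spaces are identified at $v$ with the standard ones by means of algebraic bases. We write $L(s,x,y)$ for the finite part of $L(s,x\times y^\vee)$.

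\subsection{Parameters and packets}\label{sect:par}
A \emph{cuspidal parameter} of rank $n$ is a conjugate self-dual cuspidal representation $x$ of $\GL_n(\A_F)$ such that each $x_v$ is induced from characters $(z/\bar z)^a$ with $n$ distinct exponents $a$. These are the \emph{weights} of $x$. We require them to lie all in $\Z$ or all in $\half+\Z$; this is the \emph{parity} of $x$. Cuspidal parameters of rank one are simply called \emph{characters}. They exist with any weights of a given parity, and with prescribed components at finitely many inert places. Let $\eta$ be a character with all weights $\half$. One of $x$, $x\eta$ is cohomological, so $x$ is tempered everywhere \cite{Car}.

A \emph{parameter} $\tau$ is an isobaric sum of distinct cuspidal parameters of one parity. It is \emph{regular} if its weights at each $v$ are distinct. Let $R(\tau)$ be the value at $s=1$ of the finite part of that Asai $L$-function of $\tau$ which has no pole there.

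Suppose that $\tau$ has rank $n$ and weights in $\frac{n-1}2+\Z$. For a non-split place $w$ of $F^+$, let $C(\tau_w)$ be the set of irreducible constituents of the Langlands parameter of $\tau_w$ that are conjugate self-dual of the same sign as $\tau$. The members $(V_w,\pi_w)$ of the local Vogan packet correspond to the functions $\epsilon_w:C(\tau_w)\to\{\pm1\}$, compatibly with parabolic induction. We extend $\epsilon_w$ multiplicatively to sums, with value $1$ on all other constituents. A family $(\epsilon_w)$, almost all trivial, comes from a cuspidal representation $\pi$ of a unitary group $U(V)$ if and only if
\begin{equation}\label{mult}
\prod_w\epsilon_w(x_w)=1\quad\text{for every cuspidal constituent $x$ of $\tau$}.
\end{equation}
In that case $\pi$ has multiplicity one \cite{Mok,KMSW}, and we call it a \emph{member} of $\tau$.

We call a parameter $\tau$ \emph{flexible} if the products $\prod_{w\nmid\infty}\epsilon_w(x_w)$, for the various $x$, can be given arbitrary values. A cuspidal parameter of odd rank is flexible. So is one of even rank that has a member on a space $V$ which is non-split at some finite place. Hence (D) implies flexibility.

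Say that a cuspidal parameter $\sigma$ is \emph{new at} an inert place $w$ if a ramified element of $C(\sigma_w)$ has odd multiplicity. Then $\sigma$ is flexible, and so is $\tau\boxplus\sigma$ for every flexible $\tau$ of the same parity that is unramified at $w$.

\subsection{Gan--Gross--Prasad periods}\label{sect:GGP}
Let $\tau^\sharp_w$, $\tau_w$ be tempered local parameters of ranks $n+1$, $n$. There is a unique pair of members $(V_w\oplus\<1\>,\pi_w^\sharp)$, $(V_w,\pi_w)$ with $\Hom_{U(V_w)}(\pi_w^\sharp,\pi_w)\neq0$. It is also characterized by the non-vanishing of
$$I_w(f^\sharp,f)=\int_{U(V_w)}\<\pi^\sharp_w(h)f^\sharp,f^\sharp\>\,\overline{\<\pi_w(h)f,f\>}\,dh .$$
The corresponding sign functions are
\begin{equation}\label{recipe}
\phi\mapsto\kappa^\sharp_w(\phi)\,\varepsilon(\half,\phi\times\tau_w^\vee),\qquad \phi\mapsto\kappa_w(\phi)\,\varepsilon(\half,\phi\times\tau_w^{\sharp\vee}).
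\end{equation}
See \cite{GGP,BP1,BP2,Xue}. Root numbers are taken with respect to a fixed character of $\A_F/(F+\A_{F^+})$. Each of $\kappa_w^\sharp$, $\kappa_w$ has the form $\phi\mapsto\varepsilon_{F/F^+,w}(\lambda)^{\dim\phi}$, where $\lambda\in(F^+)^\times$ depends only on normalizations. These factors have no effect on \eqref{mult}.

Let $\pi^\sharp$, $\pi$ be members of $\tau^\sharp$, $\tau$ on spaces $V^\sharp\supset V$ of dimensions $n+1$, $n$. For factorizable vectors the IINH formula \cite{BCZ} reads
\begin{equation}\label{IINH}
\frac{\big|\int_{[U(V)]}f^\sharp\bar f\,\big|^2}{\|f^\sharp\|^2\|f\|^2}=2^{-\beta}\prod_{i=1}^{n+1}L^S(i,\varepsilon_{F/F^+}^i)\cdot\frac{L^S(\half,\tau^\sharp,\tau)}{R^S(\tau^\sharp)R^S(\tau)}\prod_{w\in S}\frac{I_w(f_w^\sharp,f_w)}{\|f^\sharp_w\|^2\|f_w\|^2}.
\end{equation}
Here $\beta\in\Z$, the global measures are the Tamagawa measures, and the measures at finite places are rational. For finite $w$ the last factor is algebraic on $\Qbar$-rational vectors \cite[Lem.\ 4.1.9]{H13}.

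\section{Coherent cohomology, periods and motives}

\subsection{Types}
A \emph{type} $A$ of rank $n$ consists, for each $v$, of weights $a_1\ge\dots\ge a_n$ in $\frac{n-1}2+\Z$, each marked with a sign $+$ or $-$, such that weights with the same sign are distinct. It is \emph{regular} if all weights at each $v$ are distinct. Its \emph{degree} is the number of pairs $i<j$, summed over $v$, with signs $(-,+)$. The \emph{conjugate} type $\bar A$ is obtained by negating the weights and reversing their order. A regular type is \emph{holomorphic} if its degree is $0$. It is a \emph{ball type} if it contains exactly one minus sign.

Let $V$ have signature $(r_v,s_v)$, the numbers of plus and minus signs at $v$. We use the Shimura datum $h_v(z)={\rm diag}(1_{r_v},(\bar z/z)1_{s_v})$, a central twist of the one in \cite{GHL}. Let $K$ be its centralizer and $\q=\mathfrak k_\C\oplus\p^-$.

The type defines a discrete series or non-degenerate limit $\pi_A$ of $U(V)_\infty$. Its Harish-Chandra parameter is $\lambda=(\text{plus weights};\text{minus weights})$, and its chamber is given by the order of the weights. Let $W_A$ be the representation of $K$ with highest weight $\lambda-\rho_c+\rho(\p^+)$. Then $H^\bullet(\q,K;\pi_A\otimes W_A^\vee)$ is a line in degree $\deg A$. It is spanned by the projection of $\bigwedge^{\deg A}\p^-\otimes W_A$ onto the lowest $K$-type of $\pi_A$. Another $\pi_{A'}$ has cohomology with coefficients in $W_A^\vee$ only if $A'$ differs from $A$ in the order of equal weights \cite{H90,BHR}.

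\subsection{$Q$-periods}\label{sect:Q}
Let $\EE_A$ be the automorphic vector bundle attached to $W_A^\vee$. The cohomology groups of its canonical and subcanonical extensions have $\Qbar$-structures. These are compatible with restriction to Shimura subvarieties and with Serre duality, which pairs $\EE_A^{sub}$ with $\EE_{\bar A}^{can}$ and is computed by integration \cite{H90,Mil}. By Su's theorem \cite{Su},
$$H^\bullet(\EE_A^{can})=H^\bullet(\q,K;\CA(U(V))\otimes W_A^\vee),$$
where $\CA$ denotes the space of all automorphic forms. On the generalized Hecke eigenspace of a parameter only its members contribute, and by duality the canonical and subcanonical theories agree there.

Let $\pi$ be a member of type $A$, meaning $\pi_\infty\cong\pi_A$. Assume that equal weights, if any, occur in the order $(+,-)$. Every other order has larger degree, so $\pi_f$ occurs exactly once in degree $\deg A$ and inherits a $\Qbar$-structure. Its rational vectors are called \emph{arithmetic}. Let $Q(\pi)$ be the Petersson norm $\|f\|^2$ of the form $f$ given by a non-zero arithmetic vector and a unit vector in the lowest $K$-type. The class $[Q(\pi)]$ is well defined, since an irreducible admissible representation has at most one $\Qbar$-structure up to scalars.

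For regular $A$, the class of $\pi$ lies in a Hodge graded piece of the middle de Rham cohomology $H^D(Sh,\cF)$. Here $D=\dim Sh$ and $\cF$ is a local system of weight $0$. If $\omega$ is the harmonic representative of an arithmetic class, then
\begin{equation}\label{Qhodge}
[Q(\pi)]=\Big[(2\pi)^{-D}\int\omega\wedge\bar\omega\Big],\qquad [Q(\bar\pi)]=-[Q(\pi)].
\end{equation}
The first equality holds because the invariant volume form given by an algebraic basis of $\p^+\oplus\p^-$ is an algebraic multiple of $(2\pi i\,c_1)^D$, where $c_1$ is the first Chern form. The second is Serre duality, which shows that $\bar\omega/Q(\pi)$ is arithmetic.

\subsection{The motive and its Deligne period}
Let $\pi$ be a member of $\Pi$ of ball type, and let $M(\Pi)=\Hom(\pi_f,H^{n-1}(Sh,\cF))$, as in \cite[\S3.3]{GHL}. With our datum no central character intervenes, and the $L$-function of $M(\Pi)\otimes M(\Pi')$ is $L(s-\frac{n+n'-2}2,\Pi\times\Pi')$; see also \cite{KSZ}.

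By the theory of conjugates of Shimura varieties \cite{Mil}, the realization of $M(\Pi)$ at $\imath_v$ is computed on the ball quotient that is indefinite at $v$. For each weight $a$ of $\Pi$ at $v$ it has a line of Hodge type $(\frac{n-1}2-a,\frac{n-1}2+a)$. This line comes from the member $\pi_{v,a}$ with finite part $\pi_f$ and with its minus sign on $a$.

\begin{prop}\label{cplus}
Put $k=n+n'-2$, and suppose that $a+b\ne0$ for all weights $a$ of $\Pi$ and $b$ of $\Pi'$ at each $v$. Then, up to $\Qbar^\times$,
$$c^\pm\big(R_{F/\Q}(M(\Pi)\otimes M(\Pi'))\big)=(2\pi)^{-dnn'k/2}\prod_v\prod_{a,b}\big(Q(\pi_{v,a})Q(\pi'_{v,b})\big)^{-\sgn(a+b)/2}.$$
\end{prop}
\begin{proof}
This is a form of the computation recalled in \cite[\S1.7]{GHL}. Fix $v$. Let $\omega_{ab}$ be the tensor products of the arithmetic harmonic generators, and put $Q_{ab}=Q(\pi_{v,a})Q(\pi'_{v,b})$. Up to a unipotent change of basis, the $\omega_{ab}$ form a de Rham basis at $\imath_v$. The composite of $F_\infty$ with complex conjugation preserves de Rham structures. So by \eqref{Qhodge} the $F_\infty\omega_{ab}/Q_{ab}$ form such a basis at $\bar\imath_v$.

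Let $\delta_v$ be the determinant of a Betti basis with respect to the $\omega_{ab}$. Dividing both de Rham realizations by the middle step of the Hodge filtration, we find that $v$ contributes $\delta_v\prod_{a+b<0}Q_{ab}$ to $c^\pm$. The Poincar\'e pairing is algebraic on Betti classes, so $|\delta_v|^2\prod_{a,b}(2\pi)^kQ_{ab}$ is algebraic.

Finally $\bar\delta_v/\delta_v$ is algebraic, because the motives are polarized (cf.\ \cite[Lem.\ 1.2.7]{H13}). Indeed, conjugation of matrices defines an antiholomorphic involution of the Shimura variety that carries $\pi_f$ to $\bar\pi_f$. Its composite with conjugation of forms is antilinear and preserves both rational structures.
\end{proof}

\subsection{CM-periods and known special values}\label{sect:known}
Let $\chi$ be a character with integral weights, and $\xi$ its member with a minus sign at $v$ only. Put $q(\chi,v)=-[Q(\xi)]$; in the notation of \cite{GHL} this is $2[p(\check\chi,\bar\imath_v)]$. It is a linear function of the weights of $\chi$. We extend it by linearity to all characters and their twists of finite order. We use three known results.

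\emph{Blasius's theorem} \cite{Bla}. If $\chi$ is such a twist, with weights $a_v$, then every non-zero critical value satisfies
\begin{equation}\label{blasius}
[L(s,\chi)]=ds[2\pi]+\half\sum_v\sgn(a_v)\,q(\chi,v).
\end{equation}

\emph{The doubling method} \cite{H97,GuL,H21}, in the form recalled in \cite[\S5.3]{GHL}. Let $\Pi$ satisfy (D), let $\chi$ be a character, and let $I_v$ be the number of weights of $\Pi$ at $v$ below that of $\chi$. Every non-zero critical value satisfies
\begin{equation}\label{doubling}
[L(s,\Pi,\chi)]=dns[2\pi]+[P^{(I)}(\Pi)]+\sum_v(I_v-\tfrac n2)\,q(\chi,v).
\end{equation}
Here $[P^{(I)}(\Pi)]\equiv[Q(\pi)]$ for a holomorphic member $\pi$ with $I_v$ minus signs at $v$. If all $I_v\in\{0,n\}$, the Shimura variety is finite and $[P^{(I)}(\Pi)]=\sum_v\pm\half q(\xi_\Pi,v)$, with the sign $+$ where $I_v=0$ \cite{Lin2}.

\emph{Ratios of critical values.} For cuspidal parameters $x$, $y$ of ranks $n$, $n'$, the class
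\begin{equation}\label{ratio}
[L(s,x,y)]-dnn's[2\pi]
\end{equation}
is the same at all critical points where the value is non-zero. This is Raghuram's theorem \cite{Rag} together with the functional equation. Only the central value can vanish. So if \eqref{ratio} is defined, it can be computed at $s=\half+e$ for some $e\in\{0,\half,1\}$.

\section{Non-vanishing of central values}

The first lemma adapts the method of Burger and Sarnak \cite{BS}, as used in \cite{HLi,H14}.

\begin{lem}\label{BS}
Let $\pi^\sharp$ be a member of a parameter on $U(V^\sharp)$, and $V\subset V^\sharp$ a non-degenerate hyperplane. Let $A$ be a regular type with $\Hom_{U(V)_\infty}(\pi^\sharp_\infty,\pi_A)\neq0$. Then some cuspidal parameter has a member $\pi$ on $U(V)$, of type $A$, whose period with $\pi^\sharp$ is non-zero.
\end{lem}
\begin{proof}
Put $G=U(V^\sharp)$ and $H=U(V)$. Choose split places $w_1,w_2,w_3$, and let $S=\{v\mid\infty\}\cup\{w_1,w_2\}$. Let $\mathcal H\subset L^2([H])$ be the closure of the restrictions of the forms in $\pi^\sharp$.

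For $f\in\pi^\sharp$ and $h_S\in H_S$, put $\Phi(g)=f(gh_S)\overline{f(g)}$. For $u\in SU(V^\sharp)(F^+_{w_3})$, the integral $\int_{[H]}\Phi(hu)\,dh$ is a diagonal matrix coefficient of $\mathcal H$ at $h_S$. Average it over double cosets of $u$ tending to infinity. By strong approximation and the Howe--Moore theorem, the averages of the bounded, uniformly continuous function $\Phi$ converge pointwise to its mean over $[SU(V^\sharp)]$. Since $\det H=\det G$, the limit of our matrix coefficients is a fixed positive multiple of $\<\pi^\sharp(h_S)f,f\>$. Thus $\pi^\sharp|_{H_S}$ is weakly contained in $\mathcal H$.

Let $\pi_{w_1}$ be tempered and spherical, and let $\pi_{w_2}$ be unitary and supercuspidal. The local integrals $I_w$ of $\pi^\sharp_S$ against $\pi_S=\pi_A\otimes\pi_{w_1}\otimes\pi_{w_2}$ are non-zero. They give the Plancherel decomposition of $\pi^\sharp_S|_{H_S}$ \cite[\S6.2]{SV}, so $\pi_S$ is weakly contained in $\mathcal H$. It remains to show that a representation in the spectrum of $L^2([H])$ that is close enough to $\pi_S$ at $S$ is as required.

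At $w_1$ it is nearly tempered, so its Arthur parameter is generic. At $w_2$ it is supercuspidal, so it is cuspidal, with cuspidal base change $x$. Suppose that $z^a\bar z^{b}$ occurs in $x_v$ with $a+b\neq0$. Then both $a$ and $-b$ occur in the infinitesimal character. But $|{\rm Re}(a+b)|$ is bounded by a constant less than $1$ \cite{MS}, and this is impossible near a regular integral infinitesimal character. Hence $b=-a\in\half\Z$, and $x$ has the weights of $A$. The archimedean component is then one of finitely many discrete series. These are closed points of the unitary dual, so it is $\pi_A$.
\end{proof}

\begin{prop}\label{NV}
Let $\tau$ be a flexible regular parameter of rank $n$, and let $m\ge n$. Prescribe $m$ distinct weights at each $v$, of the parity opposite to that of $\tau$. Then there is a cuspidal parameter $\sigma$ with these weights and with $L(\half,\tau,\sigma)\neq0$, which is new at an inert place outside any given finite set.

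Moreover, the signs $\varepsilon(\half,\phi\times\sigma_w^\vee)$, for $w$ finite and $\phi\in C(\tau_w)$, may be prescribed. The only conditions are that almost all are $1$, and that the resulting global root numbers $\varepsilon(\half,x\times\sigma^\vee)$ are $1$ for all constituents $x$ of $\tau$.
\end{prop}
\begin{proof}
By flexibility, signs as in the second assertion exist; fix them. Enlarge $\tau$ to a regular parameter $\tau^\sharp=\tau\boxplus\chi_0\boxplus\dots\boxplus\chi_{m-n}$. We choose each character $\chi_i$ ramified at an inert place $w_i$ where all other summands are unramified, and we give $\chi_0$ a second such place $w_*$ outside the given set. After a twist by $\eta$, the weights of $\tau^\sharp$ lie in $\frac m2+\Z$.

Extend the prescribed signs to the sets $C(\tau^\sharp_w)$ as follows. At $w_*$ give $\chi_0$ the sign $-\varepsilon(\half,\chi_{0,w_*}\mu^{-1})^m$, where $\mu$ is the unramified conjugate self-dual character of the sign required of $\sigma$. At $w_i$ choose the sign of $\chi_i$ so that its global root number will be $1$. Give all remaining constituents the sign $1$.

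By \eqref{recipe} and \eqref{mult}, these signs and the prescribed weights define a member $\pi^\sharp$ of $\tau^\sharp$. Its space represents $1$ at every place, so it has the form $V\oplus\<1\>$. Lem.\ \ref{BS} gives a cuspidal parameter $\sigma$ with a member whose period with $\pi^\sharp$ is non-zero. By \eqref{IINH}, $L(\half,\tau^\sharp,\sigma)\ne0$. By \eqref{recipe}, the root numbers are the prescribed ones. If $\sigma$ were not new at $w_*$, its root number against $\chi_0$ there would be $\varepsilon(\half,\chi_{0,w_*}\mu^{-1})^m$, contrary to our choice.
\end{proof}

\begin{lem}\label{katz}
Given finitely many characters $\chi_i$ with weights in $\half+\Z$, there is a Hecke character $\nu$ of finite order, not necessarily conjugate self-dual, with $L(\half,\chi_i\nu)\neq0$ for all $i$.
\end{lem}
\begin{proof}
Let $p$ be an odd prime that splits completely in $F$, and let $\Gamma$ be the Galois group of the compositum of all $\Z_p$-extensions of $F$. Every CM type is $p$-ordinary. Hence for each $i$ a measure on $\Gamma$ interpolates multiples of the values $L(\half,\chi_i\nu)$ \cite{Katz,HT}. It is non-zero, because it also interpolates values in the range of absolute convergence. The Iwasawa algebra of $\Gamma$ is a domain, so the product of these measures is non-zero on some character of finite order.
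\end{proof}

\section{Modular symbols for two Eisenstein classes}

\subsection{Whittaker periods}
A \emph{mixed parameter} of rank $N$ is a sum $\tau=\boxplus_i\,x_i|\cdot|^{e_i}$, where $e_i\in\half\Z$ and the $x_i$ are twists of cuspidal parameters by characters of finite order. We require $a+e_i\in\frac{N-1}2+\Z$ for the weights $a$ of $x_i$, and
\begin{equation}\label{sep}
|a-b|>|e_i-e_j|\quad\text{for weights $a$ of $x_i$ and $b$ of $x_j$ at the same place, } i\neq j.
\end{equation}
The weights of $\tau$ are by definition those of the $x_i$. The representation $\tau_\infty$ is irreducible, generic and cohomological for some coefficient system $\cF$. Its relative Lie algebra cohomology begins with a line in degree $b_N=dN(N-1)/2$. Fix a generator of this line in the Whittaker model.

Order the $e_i$ decreasingly and let $I(\tau)$ be the induced representation. Its Eisenstein series $E(\varphi)$ is holomorphic at the point in question. Indeed, the normalized intertwining operators are holomorphic there, the completed functions $L(s,x_i\times x_j^\vee)$ are entire for $i\neq j$, and they do not vanish for $s\ge1$. Moreover $I(\tau)$ embeds in its Whittaker model \cite{JS2}. Thus $\varphi\in I(\tau)_f$ defines a closed form $\omega_\varphi$ of degree $b_N$ on
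$$X_N=\GL_N(F)\backslash\GL_N(\A_F)/\R_{>0}\,U(N)^d .$$
A subscript $\tau$ will denote the generalized eigenspace of the Hecke operators at almost all places.

\begin{prop}\label{whit}
There is $\Omega(\tau)\in\C^\times$ such that the class of $\omega_\varphi/\Omega(\tau)$ is $\Qbar$-rational if and only if $\varphi$ has a $\Qbar$-valued Whittaker function. Put $p(\tau)=[\Omega(\tau)]$. Suppose that $\tau=\boxplus_i\tau_i|\cdot|^{e_i}$ is any grouping into unitary isobaric blocks, with decreasing $e_i$. Then
$$p(\tau)\equiv\sum_ip(\tau_i)+\sum_{i<j}[L(1+e_i-e_j,\tau_i,\tau_j)],$$
with a constant depending only on the $\tau_{i,\infty}$ and the $e_i$.
\end{prop}
Here $p(\tau_i)$ refers to any cohomological twist of $\tau_i$ by a power of $|\cdot|^{1/2}$. Integral powers of $|\cdot|$ do not change it.
\begin{proof}
By \cite{Fr,FS} and the classification theorem of \cite{JS1}, $H^\bullet(X_N,\cF)_\tau$ is the cohomology of the space spanned by the derivatives of our Eisenstein series. The identity term of the constant term identifies this space with $\Ind(\bigotimes_i x_i|\cdot|^{e_i}\otimes\C[t_i])$, where $t_i$ is $\log|\det|$ on the $i$-th block. By Shapiro's lemma and Kostant's theorem, its cohomology in degree $b_N$ is that of $I(\tau)$. So $H^{b_N}(X_N,\cF)_\tau\cong I(\tau)_f$.

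For cuspidal $\tau$, the first assertion is now the uniqueness of $\Qbar$-structures. In general, restrict to the boundary face of the parabolic subgroup given by the blocks, and project to the eigenspace of $\bigotimes\tau_i|\cdot|^{e_i}$ on its Levi factor. This is a rational isomorphism
$$H^{b_N}(X_N,\cF)_\tau\longrightarrow\Ind\bigotimes_iH^{b_{n_i}}(X_{n_i},\cF_i)_{\tau_i}.$$
It sends the class of $\omega_\varphi$ to $\varphi$, up to an archimedean constant. By Shahidi's formula \cite{Sha}, the Whittaker function of $E(\varphi)$ is the product of the local Jacquet integrals at the places in $S$, divided by $\prod_{i<j}L^S(1+e_i-e_j,\tau_i,\tau_j)$. At finite places the Jacquet integrals stabilize to finite sums, so they preserve algebraicity. Both assertions follow by induction on $N$.
\end{proof}

\subsection{The regularized symbol}
Two mixed parameters $\tau$, $\tau'$ of ranks $N$, $N-1$ \emph{interlace} if \eqref{sep} holds also between the constituents of $\tau$ and those of $\tau'$, and if their weights alternate at every $v$. Then the coefficient systems of $\tau$ and $\tau'^\vee$ have a non-zero $\GL_{N-1}$-invariant pairing. All factors of $L(\half,\tau,\tau')$ are critical values, and so are those in Prop.\ \ref{whit}.

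\begin{prop}\label{symbol}
If $\tau$ and $\tau'$ interlace and $L(\half,\tau,\tau')\ne0$, then
$$[L(\half,\tau,\tau')]\equiv p(\tau)+p(\tau'^\vee).$$
\end{prop}
\begin{proof}
Put $G=\GL_N$ and $H=\GL_{N-1}$.

\emph{Step 1: a Hecke operator.} There is an unramified place $w$ of $F$ at which the Satake parameters $\alpha_i$ of $\tau$ and $\beta_j$ of $\tau'$ satisfy $\beta_j\neq q_w^{\pm1/2}\alpha_i$ for all $i,j$. For constituents whose exponents do not differ by $\half$, this follows from temperedness. In the remaining case the two unitary constituents have the same parity and no common weight. After a common twist, their Galois representations therefore have no common Hodge--Tate weight. Consider the Zariski closure of the image of the sum of all the Galois representations involved. By Sen's theorem, the condition that each such pair has no common eigenvalue defines a non-empty open subset of its identity component. Chebotarev's theorem provides $w$.

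Let $T$ be the element of the Bernstein centre of $H(F_w)$ that vanishes outside the Iwahori block and has Satake transform
$$\prod_{i,j}(Y_j-q_w^{1/2}\alpha_i)(Y_j-q_w^{-1/2}\alpha_i).$$
It is defined over $\Qbar$, and $T(\beta)\neq0$.

Let $\mathcal P$ be the set of stabilizers of the subspaces $\<{\bf e}_1,\dots,{\bf e}_a\>$, $1\le a\le N-1$, and $\<{\bf e}_1,\dots,{\bf e}_a,{\bf e}_N\>$, $0\le a\le N-2$. For $P\in\mathcal P$, the group $P\cap H$ is parabolic in $H$, and one block of the Levi factor of $P$ is also a block for $P\cap H$. On that block $(\delta_P/\delta_{P\cap H})^{1/2}=|\det|^{\pm1/2}$. This gives:
\begin{itemize}
\item[$(*)$] Let $U$ be an admissible representation of the Levi factor of $P(F_w)$. If all constituents of the unnormalized $\Ind_P^GU$ have the cuspidal support of $\tau_w$, then $T$ is locally nilpotent on the unnormalized $\Ind_{P\cap H}^HU$.
\end{itemize}
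Apply $(*)$ to the Jacquet modules of $I(\tau)_w$, which have finite length. We obtain $k$ such that, for all $\varphi$ and all $P\in\mathcal P$,
\begin{equation}\label{vanish}
\text{the constant term $E(T^k\varphi)_P$ vanishes on }G(\A_F^w)\times P(F_w)H(F_w).
\end{equation}

\emph{Step 2: relative cohomology.} In the Borel--Serre compactification $\bar X$ of $X_N$, let $Z_P$ be the union of the closed faces of type $P$ whose $w$-component lies in the closed set $P(F_w)H(F_w)$. Let $Z=\bigcup_{P\in\mathcal P}Z_P$. It is stable under $G(\A_{F,f}^w)\times H(F_w)$.

We claim that $T$ is locally nilpotent on $H^\bullet(Z,\cF)_\tau$. By Mayer--Vietoris it is enough to treat an intersection of $Z_P$ with some of the other $Z_{P'}$. This is a union of closed faces of one type $P''\subset P$, indexed at $w$ by a closed $H(F_w)$-stable subset of $P''\backslash PH$. Its cohomology is a quotient of $\Ind_{P\cap H}^HU$, where $\Ind_P^GU$ is the cohomology of all faces of type $P''$. By \cite{Fr} the latter is automorphic. By \cite{JS1}, its $\tau$-part has at $w$ the cuspidal support of $\tau_w$. Now $(*)$ proves the claim.

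The group $H^\bullet(\bar X,Z;\cF)$ is computed by forms that, together with their derivatives, have moderate growth and vanish to infinite order along $Z$. Indeed, they form a complex of fine sheaves. Off $Z$ it resolves $\cF$, and near $Z$ it is contracted by integrating from a face of $Z$. By \eqref{vanish} and the approximation of automorphic forms by their constant terms \cite[\S I.2]{MW}, $\omega_{T^k\varphi}$ is such a form. Let $c(\varphi)\in H^{b_N}(\bar X,Z;\cF)_\tau$ be its class.

Suppose that the class of $\omega_\varphi$ is rational. By the long exact sequence, $c(\varphi)$ is the sum of a rational class and a class coming from $H^{b_N-1}(Z,\cF)_\tau$. By the claim, $c(T^{l}\varphi)=T^lc(\varphi)$ is rational for large $l$.

\emph{Step 3: the pairing.} Let $Y=H(F)\backslash H(\A_F)/U(N-1)^d$, which has dimension $b_N+b_{N-1}$. Consider a point of a Siegel set of $H$, and insert $1$ into the ordered list of its diagonal entries. This places it in a Siegel set of $G$ for a Borel subgroup whose maximal parabolic subgroups lie in $\mathcal P$. The norm of the point is bounded by a power of the largest simple root.

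Hence the closure of the image of $Y$ meets the boundary of $\bar X$ only in $Z$, and $\omega_{T^{k+l}\varphi}$ decreases rapidly on $Y$. Its restriction represents the image of $c(T^l\varphi)$ in $H_c^{b_N}(Y,\cF)$. So if $\varphi\in I(\tau)_f$ and $\varphi'\in I(\tau'^\vee)_f$ have $\Qbar$-valued Whittaker functions, then
\begin{equation}\label{pairing}
\int_Y\omega_{T^{k+l}\varphi}\wedge\omega_{\varphi'}\in\Qbar\cdot\Omega(\tau)\,\Omega(\tau'^\vee).
\end{equation}

\emph{Step 4: unfolding.} By \eqref{vanish}, $E(T^{k+l}\varphi)$ is cuspidal as a function on the mirabolic subgroup, so it has the usual Whittaker expansion there. Insert $|\det|^s$ in \eqref{pairing}. The integral is entire in $s$, and for ${\rm Re}(s)\gg0$ it unfolds to a product of Rankin--Selberg integrals. At $s=0$ we obtain the product of $L(\half,\tau,\tau')$, of $T(\beta)^{k+l}$, of the normalized local integrals at finite places, and of the archimedean modular symbol.

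The finite local factors are algebraic, and they are non-zero for suitable $\varphi,\varphi'$ \cite{JPSS}. The archimedean factor depends only on $\tau_\infty$ and $\tau'_\infty$. It is non-zero for every pair of generic cohomological representations whose coefficient systems pair, by the theorem of Jin, Liu and Sun \cite{JLS}.
\end{proof}

\section{Factorization of the critical values}

Suppose that elements $q(x,v,a)\in\mathcal R$ are attached to the weights of $x$, and similarly for $y$. We put
\begin{equation}\label{bracket}
\<x,y\>=\half\sum_v\sum_{a,b}\sgn(a-b)\big(q(x,v,a)-q(y,v,b)\big),
\end{equation}
and extend this symmetric pairing additively to isobaric sums.

\begin{thm}\label{values}
One can attach elements $q(x,v,a)\in\mathcal R$ to the weights of all flexible cuspidal parameters $x$, such that:
\begin{itemize}
\item[(i)] $\sum_aq(x,v,a)=q(\xi_x,v)$ and $q(x^\vee,v,-a)=-q(x,v,a)$;
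\item[(ii)] $p(x)\equiv\half\<x,x\>$;
\item[(iii)] if $x$, $y$ have ranks $n$, $n'$, every non-zero critical value satisfies
$$[L(s,x,y)]=dnn's[2\pi]+\<x,y\>.$$
\end{itemize}
\end{thm}

\subsection{Removing the archimedean constants}
Let $x^0=\chi_1\boxplus\dots\boxplus\chi_n$, where $\chi_i$ is a character having at each $v$ the $i$-th weight of $x$. Put $\tilde p(x)=p(x)-p(x^0)$. Whenever there is a non-zero critical value, put
$$\ell(x,y)=[L(s,x,y)]-dnn's[2\pi]-\<x^0,y^0\>.$$
This is symmetric, and it is independent of $s$ by \eqref{ratio}. By \eqref{doubling}, if $x$ is flexible and $\chi$ is a character, then
\begin{equation}\label{extreme}
\ell(x,\chi)=0\quad\text{if no weight of $\chi$ lies between two weights of $x$.}
\end{equation}

Let $\tau$, $\tau'$ interlace, with $L(\half,\tau,\tau')\neq0$. Replace each constituent $x$ by $x^0$. By Lem.\ \ref{katz}, we can twist the second sum by a character of finite order so that the $L$-value of the new pair is non-zero too. By Prop.\ \ref{whit}, this twist does not change the $p(x^0)$. Apply Props.\ \ref{whit} and \ref{symbol} to both pairs, subtract, and use \eqref{blasius}. We get the exact relation
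\begin{equation}\label{master}
\sum_{x\in\tau,\,y\in\tau'}\ell(x,y)=\sum_{x\in\tau}\tilde p(x)+\sum_{y\in\tau'}\tilde p(y^\vee)+\sum_{\{x,x'\}\subset\tau}\ell(x,x')+\sum_{\{y,y'\}\subset\tau'}\ell(y,y').
\end{equation}

We shall find elements $u(x,v,a)$ with the following properties, where $(x,y)$ denotes the pairing \eqref{bracket} formed with $u$ in place of $q$:
\begin{equation}\label{goal}
\sum_au(x,v,a)=0,\quad u(x^\vee,v,-a)=-u(x,v,a),\quad \tilde p(x)=\half(x,x),\quad \ell(x,y)=(x,y).
\end{equation}
Then $q(x,v,a_i)=u(x,v,a_i)+q(\chi_i,v)$ proves the theorem. The last two formulas in \eqref{goal} satisfy \eqref{master} identically: since the weights alternate, the total coefficient of each $u(x,v,a)$ is zero.

\begin{lem}\label{complete}
Let $\tau_0$ and $\tau_0'$ be sums of terms $x|\cdot|^e$ with $-1\le e\le0$, which together satisfy \eqref{sep}. Suppose that the numbers $a+e$ have one parity in $\tau_0$ and the other in $\tau'_0$. Suppose also that, when all weights at a place are put in order, two neighbours from the same sum differ by at least $100$.

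Then one can add terms $\chi|\cdot|^2$ to $\tau_0$ and $\chi|\cdot|^{-3}$ to $\tau_0'$ so as to obtain an interlacing pair $(\tau,\tau')$. Each added character has at most one weight lying between two of the given weights, and the new factors of $L(\half,\tau,\tau')$ are non-zero.
\end{lem}
\begin{proof}
For each pair of neighbours from the same sum, add to the other sum a character with a weight near their midpoint. For each place where the lowest weight belongs to $\tau_0'$, add to $\tau_0$ a character with a weight far below it. Add further characters so that the ranks are $N$ and $N-1$, with $N$ of the required parity.

Put all weights not yet specified far above the others. Since the ranks differ by one, this can be done so as to continue the alternation at every place. Every added weight is at distance at least $10$ from all others, so \eqref{sep} holds. The new factors are non-central critical values.
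\end{proof}

\subsection{Proof of Thm.\ \ref{values}}
Let $\cC_0$ be the class of characters and $\cC_2$ the class of all flexible cuspidal parameters. Let $\cC_1\subset\cC_2$ consist of those whose weights at each place are at least $100$ apart. On $\cC_0$, \eqref{goal} holds with $u=0$. We assume \eqref{goal} on $\cC_{j-1}$ and prove it on $\cC_j$.

\emph{Step 1: definition of $u$.} Let $x\in\cC_j\setminus\cC_{j-1}$ have weights $a_{v,1}>\dots>a_{v,n}$. Its \emph{gaps} are the intervals $(a_{v,k+1},a_{v,k})$. A \emph{probe} for $x$ is a $y\in\cC_{j-1}$ for which $\ell(x,y)$ is defined and which has, over all places together, at most one weight in a gap. For a probe put
$$\phi(y)=\ell(x,y)+\half\sum_v\sum_{a,b}\sgn(a-b)\,u(y,v,b).$$

For each gap there is a probe with one weight in it, and with all its other weights as high and as widely spaced as we wish. For $j=1$ take a character with a weight near the midpoint. For $j=2$ use Prop.\ \ref{NV}. Choose one such probe for every gap. Let $\tau_0=x$, and let $\tau_0'$ be the sum of the $y|\cdot|^{-e}$, where $y$ runs over these probes and $e=e(y)\in\{0,\half,1\}$ is such that $L(\half+e,x,y)$ is a non-zero critical value.

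Criticality gives \eqref{sep} between $x$ and each probe. It also gives \eqref{sep} for weights of two probes that are separated by a weight of $x$. So Lem.\ \ref{complete} applies, and the added characters have no weight in a gap of $x$. In \eqref{master}, the terms $u(y,v,b)$ cancel by the induction hypothesis, and the added characters contribute nothing by \eqref{extreme}. What remains is
\begin{equation}\label{probes}
\sum_{y\in\tau_0'}\phi(y)=\tilde p(x).
\end{equation}

The same argument applies if one probe is replaced by an arbitrary probe with a weight in the same gap, or if a probe with no weight in a gap is added. One only has to choose the high weights of the other probes high enough. Hence $\phi(y)=0$ if $y$ has no weight in a gap, and otherwise $\phi(y)=\phi_{v,k}$ depends only on the gap. Put
$$\phi_{v,0}=\phi_{v,n}=0,\qquad u(x,v,a_{v,k})=\phi_{v,k}-\phi_{v,k-1}.$$
Then $\sum_au(x,v,a)=0$, and $\ell(x,y)=(x,y)$ for every probe $y$. By \eqref{probes}, $\tilde p(x)=\sum_{v,k}\phi_{v,k}=\half(x,x)$. The relation for $x^\vee$ follows from $\ell(x^\vee,y^\vee)=\ell(x,y)$.

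\emph{Step 2: arbitrary pairs.} Let $x,y\in\cC_j$, and let $L(\half+e,x,y)$ be a non-zero critical value with $e\in\{0,\half,1\}$. Start with $\tau_0=x$ and $\tau_0'=y|\cdot|^{-e}$. If $j=1$, Lem.\ \ref{complete} applies at once.

If $j=2$, we first fill the gaps between neighbours in the merged list of weights of $x$ and $y$. We use elements of $\cC_1$ given by Prop.\ \ref{NV}, each with one weight in the gap in question and with its other weights high and widely spaced.
\begin{itemize}
\item For each pair of neighbours belonging to $y$, choose $\sigma'$ with $L(\half,y,\sigma')\neq0$, and add $\sigma'|\cdot|^{-e}$ to $\tau_0$. Take $\sigma'$ new at a place where $x$ and the earlier $\sigma'$ are unramified.
\item Then, for each pair of neighbours belonging to $x$, choose $\sigma$ with $L(\half,x,\sigma)\neq0$, and add $\sigma$ to $\tau_0'$. If $e=0$, then $\tau_0$ is a flexible regular parameter, and we arrange $L(\half,\tau_0,\sigma)\neq0$.
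\end{itemize}
Condition \eqref{sep} persists, because each inserted weight has the exponent of its two neighbours. If $e\neq0$, the values $L(\half-e,\sigma',\sigma)$ are non-central, hence non-zero. Now apply Lem.\ \ref{complete}.

In both cases \eqref{master} holds. Every pair in it other than $(x,y)$ either lies in $\cC_{j-1}$ or consists of $x$ or $y$ and a probe. So every term other than $\ell(x,y)$ is given by \eqref{goal}. Therefore $\ell(x,y)=(x,y)$. \qed

\section{Cup products in coherent cohomology}

\subsection{Restriction of types}

\begin{defn}\label{arrow}
Let $A^\sharp$, $A$ be types of ranks $n+1$, $n$. At each place merge their weights in decreasing order, writing $\bullet$ for those of $A^\sharp$ and $\circ$ for those of $A$. We write $A^\sharp\to A$ if at each place the result is a word in the blocks $(\circ^+\bullet^+)$ and $(\bullet^-\circ^-)$, with one extra letter, in one of two ways:
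\begin{itemize}
\item[$(+)$] the word is preceded by $\bullet^+$, and the two weights in each minus block differ by $\half$;
\item[$(-)$] the word is followed by $\bullet^-$, and the two weights in each plus block differ by $\half$.
\end{itemize}
\end{defn}
Equal weights of $A^\sharp$ then occur in the order $(+,-)$, and equal weights of $A$ in the order $(-,+)$.

\begin{lem}\label{local}
Let $A^\sharp\to A$. Then $\deg A^\sharp=\deg A$ and $W_A\subset W_{A^\sharp}$. The cocycle of $\pi_{A^\sharp}$, restricted to $\bigwedge\p^-\otimes W_A$, embeds the lowest $K$-type of $\pi_A$ in that of $\pi_{A^\sharp}$. The archimedean integrals $I_v$ are non-zero on the corresponding pairs of vectors.
\end{lem}
\begin{proof}
The extra letter is involved in no pair $(-,+)$, so the degrees agree. In case $(+)$, the plus weights interlace and the minus parts of the highest weights of $W_A$ and $W_{A^\sharp}$ coincide. Case $(-)$ is symmetric. So $W_A\subset W_{A^\sharp}$.

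Let $\omega$ be the wedge product of the root vectors in $\p^-$ that are positive for the chamber. It is the same for both types, if the extra letter corresponds to the deleted coordinate. In either group, the lowest $K$-type is the Cartan product of $W$ with the $K$-type generated by $\omega$. Cartan multiplication has no zero divisors. Hence the product of $\omega$ with the highest weight vector of $W_A$ has non-zero image in the lowest $K$-type of $\pi_{A^\sharp}$. This gives the embedding.

Let $\Phi(g)$ be the compression of $\pi_A(g)$ to its lowest $K$-type. We claim that $\Phi(g)$ is positive definite for $g\in\exp\p_0$, where $\p_0$ is the real Cartan complement. For discrete series this goes back to Flensted-Jensen and J.-S.\ Li; see \cite{Sun} for all unitary representations with non-zero cohomology.

A limit $\pi_\lambda$ is a direct summand of $\pi_{\lambda+\mu}\otimes\cF_{-\mu}$, where $\pi_{\lambda+\mu}$ is a discrete series and $\cF_{-\mu}$ is finite-dimensional with lowest weight $-\mu$. Let $\Lambda$ be the lowest $K$-type of $\pi_\lambda$. The $K$-types of $\pi_{\lambda+\mu}$ have highest weights $\Lambda+\mu$ plus sums of positive roots. Hence $\Lambda$ occurs only once in the tensor product, inside $(\Lambda+\mu)\otimes\cF_{-\mu}$. So $\Phi_\lambda(g)$ is a compression of $\Phi_{\lambda+\mu}(g)\otimes\cF_{-\mu}(g)$. Both factors are positive definite on $\exp\p_0$, which proves the claim.

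Now compress $\pi_{A^\sharp}(h)$ to the lowest $K$-type of $\pi_A$, and call the result $\Phi^\sharp(h)$. The function ${\rm tr}(\Phi^\sharp(h)\Phi(h)^*)$ is $K$-invariant and positive on $\exp\p_0$. Its integral is therefore positive. By Schur orthogonality it is a positive multiple of $\prod_vI_v$.
\end{proof}

\begin{prop}\label{cup}
Let $A^\sharp\to A$ with $A$ regular. Let $\pi^\sharp$, $\pi$ be members of $\tau^\sharp$, $\tau$ of these types, on $V^\sharp\supset V$, with non-zero period. Then
$$[L(\half,\tau^\sharp,\tau)]\equiv[R(\tau^\sharp)]-[Q(\pi^\sharp)]+[R(\tau)]+[Q(\pi)].$$
\end{prop}
\begin{proof}
Restrict an arithmetic class of $\pi^\sharp$ to the Shimura variety of $U(V)\times U(V^\perp)$, and project it using $W_A\subset W_{A^\sharp}$. Evaluate it at a point of the second factor. This introduces a CM-period that depends only on the types, and that is algebraic if $V^\perp$ is totally positive. Then pair the result with an arithmetic class of $\bar\pi$, whose norm is $Q(\pi)^{-1}$.

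By Lem.\ \ref{local}, this Serre duality pairing is a fixed non-zero multiple of the period of matching vectors in the lowest $K$-types. On these vectors the archimedean factors of \eqref{IINH} are non-zero. The finite vectors can be chosen so that the other local factors are non-zero algebraic numbers. Now \eqref{IINH} gives the result.
\end{proof}

\subsection{Eisenstein classes on the unitary axis}
Let $\pi$ be a member of $\tau$ on $U(V)$, of regular type $A$ and rank $n$. Let $\rho$ be a cuspidal parameter of the same rank and parity, whose weights differ from those of $\tau$. Put $G=U(V\oplus\mathbb H^n)$, where $\mathbb H$ is the hyperbolic plane. Let $P$ be the parabolic subgroup with Levi factor $M=\GL_n\times U(V)$.

The unitary representation $\Ind_P^G(\rho_\infty\otimes\pi_A)$ is the direct sum of $2^{nd}$ limits of discrete series. Their types are obtained by inserting each weight of $\rho$ twice in $A$, with signs $(+,-)$ or $(-,+)$. Let $A^\flat$ be the type in which all these pairs are $(+,-)$. It is the only one of smallest degree. Write $W=W_{A^\flat}$ and $k=\deg A^\flat$.

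We recall the description of the boundary cohomology. The intersection of $\q$ with ${\rm Lie}(P)_\C$ is the semidirect product of $\mathfrak{gl}_n(F_\infty)_\C\oplus\q_V$ with an abelian algebra $\mathfrak v$. The latter acts on $W$ as the nilradical of a parabolic subalgebra of $\mathfrak k_\C$. By Kostant's theorem, $H^\bullet(\mathfrak v,W^\vee)$ is a sum of irreducible modules $\cF_\kappa\otimes W_\kappa^\vee$, in degrees $l(\kappa)$. Shapiro's lemma and \cite{Fr,Su} give
\begin{equation}\label{bdry}
H^\bullet(\q,K;\Ind\CA(M)\otimes W^\vee)\cong\bigoplus_\kappa\Ind\big(H^\bullet(X_n,\cF_\kappa)\otimes H^\bullet(Sh_V,\EE_\kappa^{can})\big)[-l(\kappa)].
\end{equation}
We use the following theorem of Harris and Zucker (\cite[\S\S3--4]{HZ1}; see also \cite{HZ3}). \emph{Restriction of $H^\bullet(\EE^{can})$ to the toroidal boundary stratum of $P$ is given by the constant term along $P$, followed by \eqref{bdry}. It is $\Qbar$-rational for the Betti structure on the first factor and the arithmetic structure on the second.} We only need this up to a scalar on each summand that depends on $W$ and $\kappa$.

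\begin{lem}\label{eis}
Let $\mathcal D$ be an irreducible summand of $\Ind_P^G(\rho\otimes\pi)$, of type $A^\flat$, on which the Eisenstein series $E(\cdot,0)$ is non-zero. Then $\mathcal D_f$ has a $\Qbar$-structure whose Eisenstein classes in $H^k(\EE^{can}_{A^\flat})$ are rational. The Petersson norms of the corresponding sections $\varphi$ satisfy
$$[\|\varphi\|^2]\equiv[Q(\pi)]+[\Res_{s=1}L(s,\rho,\rho)]-2p(\rho).$$
\end{lem}
\begin{proof}
Let $\CA_0\subset\CA(G)$ be the generalized Hecke eigenspace of $\tau\boxplus\rho\boxplus\rho$. This is not a discrete parameter, and $\rho$ is its only repeated constituent. By the classification, all forms in $\CA_0$ have cuspidal support $(M,\rho\otimes\tilde\pi)$, where $\tilde\pi$ is a member of $\tau$. So the constant term embeds $\CA_0$ in the direct summand
$$\bigoplus_{\tilde\pi}\Ind(\rho\otimes\tilde\pi\otimes\C[t])\subset\Ind\CA(M),\qquad t=\log|\det|.$$
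No archimedean constituent of this module has cohomology with coefficients in $W^\vee$ in degree less than $k$. The same then holds for the cokernel of the embedding. Hence restriction to the boundary is injective on the degree $k$ cohomology of $\CA_0$. A class there is rational as soon as its restriction is.

The intertwining operator at $0$ acts on $\mathcal D$ by a sign. The sign is $+1$, because $E(\cdot,0)\neq0$. So the constant term of $E(\varphi,0)$ is $2\varphi$. Since $k$ is the lowest degree, \eqref{bdry} takes the cocycle of $\pi_{A^\flat}$ to a fixed non-zero multiple of the product of the bottom-degree cocycle of $\rho_\infty$ with the cocycle of $\pi_A$.

The rational classes therefore correspond, up to an archimedean constant, to sections with values in Betti-rational vectors of $\rho$ and arithmetic vectors of $\pi$. A Betti-rational vector is $\Omega(\rho)^{-1}$ times a vector with algebraic Whittaker function. The Petersson norm of the latter is $\Res_{s=1}L(s,\rho,\rho)$, up to algebraic and archimedean factors \cite{JS1}.
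\end{proof}

Let $A^+$ be the type in which all the inserted pairs are $(-,+)$.

\begin{prop}\label{cupeis}
Let $B\to A^+$, in case $(+)$ at every place. Let $\pi^\sharp$ be a member of $\tau^\sharp$ of type $B$ on $V\oplus\mathbb H^n\oplus\<1\>$. Suppose that $L(\half,\tau^\sharp,\tau\boxplus\rho)\neq0$, and that $\Hom_{G_w}(\pi^\sharp_w,\Ind(\rho_w\otimes\pi_w))\neq0$ for all finite $w$. Then
\begin{multline*}
[L(\half,\tau^\sharp,\tau)]+2[L(\half,\tau^\sharp,\rho)]\equiv[R(\tau^\sharp)]-[Q(\pi^\sharp)]+[Q(\pi)]\\
+[R(\tau)]+2[L(1,\tau,\rho)]+2[R(\rho)]+2p(\rho^\vee).
\end{multline*}
\end{prop}
\begin{proof}
Beuzart-Plessis and Chaudouard \cite[\S1.2]{BPC} prove \eqref{IINH} with $f$ replaced by the Eisenstein series $E(\varphi,it)$, for real $t\neq0$. In their formula $\|f\|$ becomes $\|\varphi\|$, and $\tau$ becomes $\tau\boxplus\rho|\cdot|^{it}\boxplus\rho|\cdot|^{-it}$. The factor $R(\tau)$ becomes the residue at $s=1$ of the Asai $L$-function of this sum, namely
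$$R(\tau)\,|L(1+it,\tau,\rho)|^2\,|L(1+2it,\rho,{\rm As}^{(-1)^n})|^2\,\Res_{s=1}L(s,\rho,\rho).$$
The period converges absolutely because $\pi^\sharp$ is cuspidal. All terms are continuous at $t=0$, where the third factor is $R(\rho)^2$. So the formula holds at $t=0$.

By the hypotheses and Lem.\ \ref{local}, the period is then non-zero on the lowest $K$-type of an irreducible summand of type $A^+$. The complex conjugate of this summand has type $(\bar A)^\flat$, and Lem.\ \ref{eis} applies to it with $\bar\pi$ and $\rho^\vee$. An arithmetic class of $\pi^\sharp$ restricts to a rational class of the subcanonical extension. Its Serre pairing with a rational Eisenstein class is algebraic. We conclude as in Prop.\ \ref{cup}; the two residues cancel.
\end{proof}

\section{Proof of the period relations}

\subsection{Reduction to a statement about types}
Let $\tau$ be a parameter with flexible constituents and with the weights of a type $A$. Let $h(\tau,A)$ be the sum of the $q(x,v,a)$ over all weights $a$ with a minus sign, where $x$ is the constituent to which $a$ belongs. For a member $\pi$ of $\tau$ of type $A$, put
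$$\delta(\pi)=[Q(\pi)]+h(\tau,A).$$
Call a regular type $A$ \emph{good} if $\delta(\pi)$ has the same value for all members of type $A$ of all flexible parameters. Types of rank one are good. By \eqref{Qhodge} and Thm.\ \ref{values}(i), $A$ is good if and only if $\bar A$ is.

If $A^\sharp\to A$, then
\begin{equation}\label{count}
\<\tau^\sharp,\tau\>-\half\<\tau^\sharp,\tau^\sharp\>-\half\<\tau,\tau\>\equiv h(\tau^\sharp,A^\sharp)-h(\tau,A).
\end{equation}
Here equal weights are assigned to the constituents in any fixed way, and they are compared by their order in the type. To check \eqref{count}, let $N_\bullet$ and $N_\circ$ count the letters that precede a given letter. On the left, the coefficient of a letter $\bullet$ is $N_\bullet-N_\circ$, and that of a letter $\circ$ is $1+N_\circ-N_\bullet$. In case $(+)$ this gives equality. In case $(-)$ the two sides differ by the full sums of the $q$'s at that place, which depend only on the weights.

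\begin{lem}\label{step}
\begin{itemize}
\item[(a)] If $\tau$ is a flexible regular parameter of rank $n$ with weights in $\frac{n-1}2+\Z$, then $[R(\tau)]\equiv\half\<\tau,\tau\>$.
\item[(b)] Let $A^\sharp\to A$, where $A$ is regular and good. Let $\pi^\sharp$ be a member of type $A^\sharp$ of a parameter $\tau^\sharp$ with flexible constituents. Then
$$\delta(\pi^\sharp)+\half\<\tau^\sharp,\tau^\sharp\>-[R(\tau^\sharp)]\equiv0.$$
In particular, $A^\sharp$ is good if it is regular.
\end{itemize}
\end{lem}
\begin{proof}
Let $A^\sharp\to A$ with $A$ regular, and let $\pi^\sharp$ be as in (b). Choose a hyperplane $V\subset V^\sharp$ with the signatures of $A$. If $\dim V$ is even, choose it non-split at some finite place. Lems.\ \ref{local} and \ref{BS} give a member $\pi$ of type $A$ of a cuspidal parameter $\tau$, with non-zero period. By the choice of $V$, $\tau$ is flexible. Prop.\ \ref{cup}, Thm.\ \ref{values} and \eqref{count} give
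\begin{equation}\label{transfer}
\delta(\pi^\sharp)+\half\<\tau^\sharp,\tau^\sharp\>-[R(\tau^\sharp)]\equiv\delta(\pi)+[R(\tau)]-\half\<\tau,\tau\>.
\end{equation}
A flexible regular parameter has a member with plus signs only. For such members the Shimura datum is trivial and $\delta=0$. So (a) follows from \eqref{transfer} by induction on the rank, starting from $R(\chi)=L(1,\varepsilon_{F/F^+})$. Then \eqref{transfer} gives (b).
\end{proof}

A \emph{simple move} deletes, at each place, an initial plus or a final minus. It then raises the remaining plus weights by $\half$ and lowers the remaining minus weights by $\half$. If the result is a regular type, the move is an instance of Def.\ \ref{arrow}. Simple moves preserve holomorphic types. Hence \emph{every holomorphic type is good}.

\subsection{Separating consecutive weights}
A ball type with three consecutive weights marked $+,-,+$ admits no such move, and neither does its conjugate. The next lemma deals with this case.

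Let $A$ be a regular type of rank $n\ge2$, and let $L$ be a positive integer. Let $A'$ be obtained from $A$ by moving one plus weight at one place, without reaching either of its neighbours. At each place choose $c_1>\dots>c_n$ in $\frac{n-1}2+\Z$, far above all weights of $A$ and $A'$, and far apart compared with $L$. Let $\tilde A$ be $A'$ preceded at each place by
$$(c_1,-),\ (c_1-L,+),\ \dots,\ (c_n,-),\ (c_n-L,+).$$

\begin{lem}\label{zigzag}
If $\tilde A$ is good, then $A$ is good.
\end{lem}
\begin{proof}
\emph{Step 1: the intermediate type.} Let $A^+$ be $A$ preceded by the pairs $(c_i,-),(c_i,+)$. The types $A^+$ and $\tilde A$ have the same signs and the same minus weights. Write $a_i$ and $\tilde a_i$ for their weights at a place. Define a type $B$ of rank $3n+1$ by a large initial plus weight, followed by
$$b_i=a_i+\half\ \text{ for a minus sign},\qquad b_i=\min(a_i,\tilde a_i)-\half\ \text{ for a plus sign}.$$
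Then $B\to A^+$ and $B\to\tilde A$, in case $(+)$ at every place. Equal weights of $B$ occur only among the last $n$. We can therefore divide the weights of $B$ at each place into two sets $B_1$ and $B_2$ without repetitions, of sizes $n$ and $2n+1$.

\emph{Step 2: the auxiliary parameters.} Let $\pi$ be a member of type $A$ of a flexible parameter $\tau$, on $V$, with sign functions $\epsilon_w$. We apply Prop.\ \ref{NV} three times.
\begin{itemize}
\item Choose $\sigma_1$ of rank $n$, with weights $B_1$, such that $L(\half,\tau,\sigma_1)\neq0$.
\item Choose $\rho$ of rank $n$, with weights $c_i$, such that $L(\half,\sigma_1,\rho)\neq0$. Take it new at a place where $\tau$ is unramified, so that $\tau\boxplus\rho$ is flexible.
\item Choose $\sigma_2$ of rank $2n+1$, with weights $B_2$, such that $L(\half,\tau\boxplus\rho,\sigma_2)\neq0$ and
\begin{equation}\label{signs}
\kappa_w(\phi)\,\varepsilon(\half,\phi\times\sigma_{1,w}^\vee)\,\varepsilon(\half,\phi\times\sigma_{2,w}^\vee)=\epsilon_w(\phi)\qquad(w\text{ finite},\ \phi\in C(\tau_w)).
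\end{equation}
\end{itemize}
We must check that \eqref{signs} is an admissible prescription. By Lem.\ \ref{local}, $(\pi_B,\pi_{A^+})$ is the distinguished archimedean pair, and $\pi_{A^+}$ is a summand of a representation induced from $\pi_A$. So \eqref{signs} holds automatically at the archimedean places. Let $x$ be a constituent of $\tau$. We have $\varepsilon(\half,x\times\sigma_1^\vee)=1$, because the central value is non-zero. Together with \eqref{mult} for $\pi$, this shows that the prescribed global root number of $x\times\sigma_2^\vee$ is $1$. The root number of $\rho\times\sigma_2^\vee$ can be adjusted independently, at the place where $\rho$ is new.

\emph{Step 3: the singular representation.} Put $\tau^\sharp=\sigma_1\boxplus\sigma_2$ and $\tau^+=\tau\boxplus\rho\boxplus\rho$. At each place consider the distinguished pair of members of $(\tau^\sharp_w,\tau^+_w)$. By \eqref{signs}, the second is a summand of $\Ind(\rho_w\otimes\pi_w)$. The first members satisfy \eqref{mult}, because $\varepsilon(\half,\sigma_i\times\tau^{+\vee})=1$ for $i=1,2$. They therefore form a member $\pi^\sharp$ of $\tau^\sharp$, of type $B$, on $V\oplus\mathbb H^n\oplus\<1\>$. All hypotheses of Prop.\ \ref{cupeis} hold.

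\emph{Step 4: comparison.} By Thm.\ \ref{values} and Lem.\ \ref{step}(a), the last four terms in Prop.\ \ref{cupeis} are
$$\equiv\half\<\tau,\tau\>+2\<\tau,\rho\>+2\<\rho,\rho\>=\half\<\tau^+,\tau^+\>.$$
Moreover $h(\tau^+,A^+)\equiv h(\tau,A)$, by Thm.\ \ref{values}(i) for $\rho$. So Prop.\ \ref{cupeis} and \eqref{count} give
$$\delta(\pi)\equiv\delta(\pi^\sharp)+\half\<\tau^\sharp,\tau^\sharp\>-[R(\tau^\sharp)].$$
The right-hand side is $\equiv0$ by Lem.\ \ref{step}(b) for $B\to\tilde A$. All archimedean choices were independent of $\pi$, so $A$ is good.
\end{proof}

The factor $L(1,\sigma_1,\sigma_2)$ of $R(\tau^\sharp)$ need not be critical. It is never evaluated, since it cancels between the two cup products.

\begin{prop}\label{ballgood}
Every ball type is good.
\end{prop}
\begin{proof}
Let the minus sign be on $a_k$ at $v_0$, and put $L=n+2$. Raise $a_1,\dots,a_{k-1}$ by $L$, in this order, and then lower $a_n,\dots,a_{k+1}$ by $L$. At each step apply Lem.\ \ref{zigzag} to the type reached so far. This reduces us to a regular type whose signs at every place are $(-,+)^t$ followed by the original signs, and in which neighbours of opposite sign differ by at least $L$.

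Delete the initial minus by a simple move of the conjugate type, and then the initial plus by a simple move. The two shifts cancel. After $t$ repetitions we are left with a ball type of rank $n$ whose minus weight is at distance at least $L$ from its neighbours. Now $k-1$ simple moves and $n-k$ simple moves of the conjugate type reduce it to rank one. All intermediate types are regular, so Lem.\ \ref{step}(b) applies at each step.
\end{proof}

\subsection{The constant}
It remains to compute $\delta$ in one example of each ball type. We use cup products of theta series of degree one, an idea that goes back to \cite{And} and is developed in \cite{BMM}.

\begin{lem}\label{ranktwo}
Let $\pi$ be a member of holomorphic ball type of a regular parameter $\mu\boxplus\chi$ of rank two. Then $\delta(\pi)=0$.
\end{lem}
\begin{proof}
Choose a line in $V$ whose orthogonal complement is totally positive. Its special points are dense, so $\pi$ has a non-zero period on its lowest $K$-type with some character $\xi$ of the unitary group of this line. We are in case $(+)$ of Def.\ \ref{arrow}.

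In the proof of Prop.\ \ref{cup}, the period of arithmetic forms is now a finite sum of algebraic numbers. The archimedean integrals are taken over a compact torus of rational volume, so they are algebraic too. In \eqref{IINH}, the product of abelian $L$-values contributes $\pi^{3d}$. By \eqref{blasius}, the central value contributes $\pi^d$ and the two Asai values contribute $\pi^{3d}$ and $\pi^d$, in each case apart from CM-periods. So the powers of $\pi$ cancel. Since \eqref{count} is an equality in case $(+)$, we get $\delta(\pi)=\delta(\xi)=0$.
\end{proof}

\begin{prop}\label{example}
For every ball type $A$, some flexible parameter has a member $\pi$ of type $A$ with $\delta(\pi)=0$.
\end{prop}
\begin{proof}
For $n=1$ this is the definition of $q$. For $n=2$ use Lem.\ \ref{ranktwo} and conjugation. Let $n\geq3$, with the minus sign on $a_k$ at $v_0$.

\emph{Step 1: a theta lift.} Let $\chi$ be a character with weight $a_k$ at $v_0$, and with the lowest weight of $A$ at the other places. Let $\sigma$ be a flexible cuspidal parameter with the remaining weights (Prop.\ \ref{NV}). We take $\chi$ ramified at an inert place $w$ where $\sigma$ is unramified. Then $\sigma\boxplus\chi$ is flexible.

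Let $U=U_1\oplus\dots\oplus U_{n-1}$ be a sum of skew-hermitian lines. We take them positive at all archimedean places, except that $U_j$ is negative at $v_0$ for $j\ge k$. The convention is that for a positive line the Fock model of $U(n)$ is a twist of $\Sym(\C^n)$. Use splitting characters $\chi_j$ for the $U_j$, with $\prod\chi_j=\chi$.

By \cite{Paul}, $\pi_A$ is the theta lift of a discrete series of $U(U)_\infty$, and its lowest $K$-type is the image of a space of joint harmonics. By flexibility we may choose $U$ so that this discrete series belongs to a member $\pi_U$ of the appropriate twist of $\sigma$. At each finite place, $\pi_U$ has a non-zero lift to at least one hermitian space of dimension $n$, and at $w$ it lifts to both \cite{GI}. So there is a global $V$, with the signatures of $A$, to which all local lifts are non-zero. The function $L(s,\sigma,\chi)$ is entire and non-zero at $1$. Hence the global lift $\pi$ is non-zero and cuspidal \cite{Yam}. It is a member of $\sigma\boxplus\chi$ of type $A$. We must show that $[Q(\pi)]=-q(\chi,v_0)$.

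\emph{Step 2: classes of degree one.} Let $X$ be the Shimura variety of $V$. Say that a class $c\in H^\bullet(X,\cF)$ has \emph{modulus} $Q>0$ if both $c$ and $\bar c/Q$ are $\Qbar$-rational in algebraic de Rham cohomology. Moduli multiply under cup products.

Let $U_j$ be positive at $v_0$. Its Fock model there is $\C[z_1,\dots,z_n]$, and a basis $X_i$ of $\p^+$ acts by multiplication by $z_iz_n$. For $m\geq 0$, the map
$$\p^+\otimes\Sym^m(\C^n)\to\C[z_1,\dots,z_n],\qquad X_i\otimes f\mapsto z_if(z_1,\dots,z_{n-1},0),$$
is a $(\g,K)$-cocycle, after the twist by a power of the determinant fixed by $\chi_j$. Together with symmetric powers at the other places, it defines theta series that are holomorphic $1$-forms with values in the top Hodge step of a local system $\cF_j$. We claim that their classes are linear combinations of holomorphic classes of modulus $Q_j$, where $[Q_j]=-q(\chi_j,v_0)$.

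Choose an anisotropic plane $V_2\subset V$ of signature $(1,1)$ at $v_0$. Let $r$ be the restriction to all Hecke translates of its Shimura curve, which is compact. As in \cite{Oda}, $r$ is injective on $H^1(X,\cF)$ for every $\cF$. Indeed $\dim X\ge2$, so $H^1$ is $L^2$-cohomology even if $X$ is not compact \cite{Zuc}. By \cite{VZ} each class is the sum of a holomorphic form with values in the top Hodge step and the conjugate of such a form. These forms inject into the cohomology of a compact curve, and the tangent directions of our curves are dense.

The Weil representation factors along $V=V_2\oplus V_2^\perp$. So $r$ maps our theta series to sums of holomorphic members $\pi_2$ of parameters $\mu\boxplus\chi_j$, with the minus sign on the weight of $\chi_j$. By \eqref{mult}, $\pi_{2,f}$ occurs only once in $H^1$. By \eqref{Qhodge} and Lem.\ \ref{ranktwo}, its arithmetic classes have modulus $Q_j$.

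The holomorphic classes on $X$ whose restrictions lie in the sum of these $\pi_2$ form a subspace defined over $\Qbar$. If $c$ is rational in this subspace, then $r(\bar c/Q_j)$ is rational. By injectivity, so is $\bar c/Q_j$. This proves the claim. For a line that is negative at $v_0$, complex conjugation gives the same statement for antiholomorphic classes.

\emph{Step 3: the product.} Let $\cF$ be the coefficient system of $\pi$, and $\lambda$ the highest weight of its dual. At $v_0$ take $m=\lambda_j-\lambda_k$ for $j<k$, and $m=\lambda_k-\lambda_{j+1}$ for $j\ge k$. At the other places take $m=\lambda_j-\lambda_n$. Then $\cF$ is a quotient of $\bigotimes\cF_j$, and the cup products of our theta series give classes in $H^{n-1}(X,\cF)$.

Evaluate the product cocycle at $v_0$ on
$$X_1\wedge\dots\wedge X_{k-1}\wedge\bar X_k\wedge\dots\wedge\bar X_{n-1}$$
and on the highest weight vector of $\cF^\vee$ for the chamber of $A$. The result is a non-zero product of principal minors of two matrices of variables. The first involves $z_1,\dots,z_{k-1}$ for the positive lines, and the second involves $z_k,\dots,z_{n-1}$ for the negative lines. This is a joint harmonic, and it is the highest weight vector of the lowest $K$-type of $\pi_A$. The same holds at the other places.

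Hence the Poincar\'e pairing of our cup product with a class of $\bar\pi$ is a non-zero multiple of the value at the identity of a theta lift from $\pi$ to $U(U)$. For suitable finite data this lift is a non-zero function. By real approximation it is non-zero at a point with trivial archimedean component. We absorb that point into the finite Schwartz function. So some cup product has non-zero projection to the $\pi_f$-part of $H^{n-1}(X,\cF)$.

By Step 2, the $\pi_f$-part then contains a non-zero class of modulus $\prod_jQ_j$, which is pure of the Hodge type of $\pi$. By \eqref{Qhodge} and Poincar\'e duality in de Rham cohomology,
$$[Q(\pi)]=\sum_j[Q_j]=-q(\chi,v_0).\qedhere$$
\end{proof}

\subsection{Proof of Thm.\ \ref{thmA} and Thm.\ \ref{thmB}}
By (D), $\Pi$ and $\Pi'$ are flexible. Let $a_{v,1}>\dots>a_{v,n}$ be the weights of $\Pi$. Define positive real numbers $P^{(i)}(\Pi,\imath_v)$, up to algebraic factors, by
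\begin{equation}\label{defP}
[P^{(i)}(\Pi,\imath_v)]=\half q(\xi_\Pi,v)-\sum_{k>n-i}q(\Pi,v,a_{v,k}).
\end{equation}
The values for $i=0$ and $i=n$ are as stated, by Thm.\ \ref{values}(i). The critical values are real, since $\Pi$ and $\Pi'$ are conjugate self-dual. Apply Thm.\ \ref{values}(iii) to $(\Pi,\Pi'^\vee)$, and group the terms of $\<\Pi,\Pi'^\vee\>$ according to the split indices. This gives the formula for $L^S(s_0,\Pi\times\Pi')$ in Thm.\ \ref{thmA}; if the value is zero there is nothing to prove.

Since holomorphic types are good, the difference
$$[P^{(I)}(\Pi)]-\sum_v[P^{(I_v)}(\Pi,\imath_v)]$$
depends only on $I$ and on the weights. Choose a character $\chi$, of the parity opposite to that of $\Pi$, with exactly $I_v$ weights of $\Pi$ below its weight at each $v$. By Prop.\ \ref{NV} applied to $\chi$, there is a flexible cuspidal parameter $\Pi_1$ with the weights of $\Pi$ and with $L(\half,\Pi_1,\chi)\neq0$. Comparing \eqref{doubling} with Thm.\ \ref{values}(iii) shows that the difference vanishes for $\Pi_1$. So it vanishes for $\Pi$, and Thm.\ \ref{thmA} is proved.

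By Props.\ \ref{ballgood} and \ref{example}, every member $\pi$ of $\Pi$ of ball type, with its minus sign on the weight $a$ at $v$, satisfies
$$[Q(\pi)]=-q(\Pi,v,a).$$
The member with its minus sign on $a_{v,k}$ has degree $n-k$. So \eqref{defP} is Thm.\ \ref{thmB}(a). Finally, substitute this equality in Prop.\ \ref{cplus}. With $s_0=m-\frac{n+n'-2}2$ we obtain
$$\big[(2\pi)^{dnn'm}\,c^\pm\big(R_{F/\Q}(M(\Pi)\otimes M(\Pi'))\big)\big]=dnn's_0[2\pi]+\<\Pi,\Pi'^\vee\>.$$
By Thm.\ \ref{values}(iii), this is the class of the critical value whenever that value is non-zero. Both numbers are real up to $\Qbar^\times$, so Thm.\ \ref{thmB}(b) follows. \qed

\begin{thebibliography}{AGIKMS}\small
\bibitem[And]{And} G. W. Anderson, Theta functions and holomorphic differential forms on compact quotients of bounded symmetric domains, Duke Math. J. 50 (1983).
\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
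\bibitem[BMM]{BMM} N. Bergeron, J. Millson, C. M\oe glin, The Hodge conjecture and arithmetic quotients of complex balls, Acta Math. 216 (2016).
\bibitem[BP1]{BP1} R. Beuzart-Plessis, Endoscopie et conjecture locale raffin\'ee de Gan--Gross--Prasad pour les groupes unitaires, Compos. Math. 151 (2015).
\bibitem[BP2]{BP2} R. Beuzart-Plessis, A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case, Ast\'erisque 418 (2020).
\bibitem[BPC]{BPC} R. Beuzart-Plessis, P.-H. Chaudouard, The global Gan--Gross--Prasad conjecture for unitary groups II. From Eisenstein series to Bessel periods, arXiv:2302.12331.
\bibitem[BCZ]{BCZ} R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor, The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case, Publ. Math. IH\'ES 135 (2022).
\bibitem[Bla]{Bla} D. Blasius, On the critical values of Hecke $L$-series, Ann. of Math. 124 (1986).
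\bibitem[BHR]{BHR} D. Blasius, M. Harris, D. Ramakrishnan, Coherent cohomology, limits of discrete series, and Galois conjugation, Duke Math. J. 73 (1994).
\bibitem[BS]{BS} M. Burger, P. Sarnak, Ramanujan duals II, Invent. Math. 106 (1991).
\bibitem[Car]{Car} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. 161 (2012).
\bibitem[Che]{Chen} S.-Y. Chen, Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture, preprint (2022).
\bibitem[Del]{Del} P. Deligne, Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales, Proc. Sympos. Pure Math. 33, part 2 (1979).
\bibitem[Fac]{Fac} Factorization of global arithmetic automorphic periods on unitary groups, arXiv:2612.44046.
\bibitem[Fr]{Fr} J. Franke, Harmonic analysis in weighted $L_2$-spaces, Ann. Sci. \'ENS 31 (1998).
\bibitem[FS]{FS} J. Franke, J. Schwermer, A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups, Math. Ann. 311 (1998).
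\bibitem[GGP]{GGP} W. T. Gan, B. Gross, D. Prasad, Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups, Ast\'erisque 346 (2012).
\bibitem[GI]{GI} W. T. Gan, A. Ichino, The Gross--Prasad conjecture and local theta correspondence, Invent. Math. 206 (2016).
\bibitem[GHL]{GHL} H. Grobner, M. Harris, J. Lin, Deligne's conjecture for automorphic motives over CM-fields, arXiv:1802.02958.
\bibitem[GHL2]{GHL2} H. Grobner, M. Harris, J. Lin, Factorization of periods, construction of automorphic motives and Deligne's conjecture over CM-fields, arXiv:2509.02303.
\bibitem[GL]{GL} H. Grobner, J. Lin, Special values of $L$-functions and the refined Gan--Gross--Prasad conjecture, Amer. J. Math. 143 (2021).
\bibitem[GuL]{GuL} L. Guerberoff, J. Lin, Galois equivariance of critical values of $L$-functions for unitary groups, preprint (2016).
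\bibitem[H90]{H90} M. Harris, Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes, J. Differential Geom. 32 (1990).
\bibitem[H97]{H97} M. Harris, $L$-functions and periods of polarized regular motives, J. reine angew. Math. 483 (1997).
\bibitem[H07]{H07} M. Harris, Cohomological automorphic forms on unitary groups II, in: Harmonic analysis, group representations, automorphic forms and invariant theory, World Scientific (2007).
\bibitem[H13]{H13} M. Harris, $L$-functions and periods of adjoint motives, Algebra Number Theory 7 (2013).
\bibitem[H14]{H14} M. Harris, Testing rationality of coherent cohomology of Shimura varieties, Contemp. Math. 614 (2014).
\bibitem[H21]{H21} M. Harris, Shimura varieties for unitary groups and the doubling method, in: Relative trace formulas, Springer (2021).
\bibitem[HL]{HLi} M. Harris, J.-S. Li, A Lefschetz property for subvarieties of Shimura varieties, J. Algebraic Geom. 7 (1998).
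\bibitem[HZ1]{HZ1} M. Harris, S. Zucker, Boundary cohomology of Shimura varieties I, Ann. Sci. \'ENS 27 (1994).
\bibitem[HZ3]{HZ3} M. Harris, S. Zucker, Boundary cohomology of Shimura varieties III, M\'em. Soc. Math. Fr. 85 (2001).
\bibitem[HT]{HT} H. Hida, J. Tilouine, Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules, Ann. Sci. \'ENS 26 (1993).
\bibitem[IY]{IY} A. Ichino, S. Yamana, Periods of automorphic forms: the case of $\GL_{n+1}\times\GL_n$, Compos. Math. 151 (2015).
\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, Rankin--Selberg convolutions, Amer. J. Math. 105 (1983).
\bibitem[JS1]{JS1} H. Jacquet, J. Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. 103 (1981).
\bibitem[JS2]{JS2} H. Jacquet, J. Shalika, The Whittaker models of induced representations, Pacific J. Math. 109 (1983).
\bibitem[Jan]{Jan} F. Januszewski, The archimedean Ichino--Ikeda constant for $U(n-1,1)\supset U(n-2,1)$ and period relations of Grobner, Harris and Lin, arXiv:2611.39944.
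\bibitem[JLS]{JLS} Y. Jin, D. Liu, B. Sun, Archimedean period relations for Rankin--Selberg convolutions, arXiv:2412.18805.
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.
\bibitem[Kat]{Katz} N. Katz, $p$-adic $L$-functions for CM fields, Invent. Math. 49 (1978).
\bibitem[KSZ]{KSZ} M. Kisin, S. W. Shin, Y. Zhu, The stable trace formula for Shimura varieties of abelian type, arXiv:2110.05381.
\bibitem[Lin]{Lin} J. Lin, Special values of automorphic $L$-functions for $\GL_n\times\GL_{n'}$ over CM fields, factorization and functoriality of arithmetic automorphic periods, arXiv:1511.03519.
\bibitem[Lin2]{Lin2} J. Lin, Factorization of arithmetic automorphic periods, arXiv:1705.01400.
\bibitem[Mil]{Mil} J. S. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press (1990).
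\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge Univ. Press (1995).
\bibitem[Mok]{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[MS]{MS} W. M\"uller, B. Speh, Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$, Geom. Funct. Anal. 14 (2004).
\bibitem[Oda]{Oda} T. Oda, A note on the Albanese variety of an arithmetic quotient of the complex hyperball, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem[Pau]{Paul} A. Paul, Howe correspondence for real unitary groups II, Proc. Amer. Math. Soc. 128 (2000).
\bibitem[Rag]{Rag} A. Raghuram, Eisenstein cohomology for $\GL(N)$ and the special values of Rankin--Selberg $L$-functions over a totally imaginary number field, arXiv:2207.03393.
\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, Periods and harmonic analysis on spherical varieties, Ast\'erisque 396 (2017).
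\bibitem[Sha]{Sha} F. Shahidi, Eisenstein series and automorphic $L$-functions, AMS Colloq. Publ. 58 (2010).
\bibitem[Su]{Su} J. Su, Coherent cohomology of Shimura varieties and automorphic forms, arXiv:1810.12056.
\bibitem[Sun]{Sun} B. Sun, Matrix coefficients and representations of real reductive groups, thesis, Hong Kong University of Science and Technology (2004).
\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, Unitary representations with non-zero cohomology, Compos. Math. 53 (1984).
\bibitem[Xue]{Xue} H. Xue, Bessel models for real unitary groups: the tempered case, Duke Math. J. 172 (2023).
\bibitem[Yam]{Yam} S. Yamana, $L$-functions and theta correspondence for classical groups, Invent. Math. 196 (2014).
\bibitem[Zuc]{Zuc} S. Zucker, $L_2$ cohomology of warped products and arithmetic groups, Invent. Math. 70 (1982).
\end{thebibliography}

\end{document}
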